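\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\def\l{\lambda}\def\G{\Gamma}\def\s{\sigma}\def\e{\varepsilon}
\def\sG{\mathsf G}\def\sJ{\mathsf J}\def\sa{\mathsf a}
\def\A{\mathcal A}\def\B{\mathcal B}\def\CC{\mathcal C}\def\K{\mathcal K}
\def\Z{\mathbb Z}\def\R{\mathbb R}

\begin{document}
\title{Local limit theorem beyond negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wp(t,x,y)$ be the heat kernel of a regular cover of a closed Riemannian manifold. Suppose that the deck group is not virtually cyclic, has a contracting element, and has rapid decay of degree two. We prove that, whatever the metric,
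\[ t^{3/2}e^{\l_0t}\wp(t,x,y)\sim C_0(x,y)+C_1(x,y)t^{-1}+\cdots,\qquad C_0>0. \]
Among closed orientable $3$-manifolds with non-amenable fundamental group and no Sol summand, this law holds on the universal cover exactly for those that are not Seifert fibred. In particular it holds for non-geometric graph manifolds, whose groups are not relatively hyperbolic.

The proof cuts the Green function along an acylindrical action on a quasi-tree. This gives a polynomial equation in a Banach space with Fredholm linearization.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected regular cover of a closed Riemannian manifold $M$, with non-amenable deck group $\G$. Write $\Delta\ge0$ for the Laplacian of $X$, $\wp(t,x,y)$ for the kernel of $e^{-t\Delta}$, and $\l_0$ for the bottom of the $L^2$ spectrum, which is positive \cite{Br}. When $M$ is negatively curved and $X$ is its universal cover, Ledrappier and Lim \cite{LL} proved that
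\begin{equation}\label{llt}
\lim_{t\to\infty}t^{3/2}e^{\l_0t}\wp(t,x,y)\quad\text{exists and is positive.}
\end{equation}
We give a condition on the group alone which forces \eqref{llt} for every metric.

Let $\G$ act by isometries on a geodesic metric space $\mathcal S$, fix $p_0\in\mathcal S$, and put $\varrho(g,h)=d_{\mathcal S}(gp_0,hp_0)$. The action is \emph{proper} if $\varrho$-balls are finite. An element $\gamma_0$ is \emph{contracting} if $j\mapsto\gamma_0^jp_0$ is a quasi-isometric embedding of $\Z$ and, for some $C$, every geodesic segment at distance at least $C$ from this orbit has a nearest point projection to it of diameter at most $C$. We say that $\G$ has \emph{rapid decay of degree two} for $\varrho$ if convolution on $\ell^2(\G)$ satisfies
\begin{equation}\tag{RD$_2$}
\|\phi\|_{\rm op}\le C(1+R)^2\|\phi\|_2\quad\text{whenever }\operatorname{supp}\phi\subset\{\varrho(e,\cdot)\le R\}.
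\end{equation}
If $\varrho$ is not specified, it is the word metric of a finite generating set. For proper cobounded actions the two meanings agree.

\begin{theo}[Local Limit Theorem]\label{main}
Assume that $\G$ is not virtually cyclic, acts properly with a contracting element, and satisfies {\rm(RD$_2$)} for the corresponding $\varrho$. Then there are functions $C_j$ on $X\times X$, with $C_0>0$, such that for all $x,y\in X$ and all $J\ge0$, as $t\to\infty$,
\begin{equation}\label{exp}
\wp(t,x,y)=e^{-\l_0t}\,t^{-3/2}\Big(\sum_{j=0}^{J}C_j(x,y)t^{-j}+O(t^{-J-1})\Big).
\end{equation}
\end{theo}

In dimension three, Theorem~\ref{main} makes \eqref{llt} a topological question.

\begin{theo}\label{three}
Let $M$ be a closed orientable Riemannian $3$-manifold with non-amenable fundamental group, none of whose prime summands is a Sol manifold, and let $X$ be its universal cover. If $M$ is not Seifert fibred, then \eqref{exp} holds with $C_0>0$. If $M$ is Seifert fibred, then $t^{3/2}e^{\l_0t}\wp(t,x,y)\to0$.
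\end{theo}

\begin{cor}\label{cor}
The expansion \eqref{exp} holds, with $C_0>0$, in the following cases:
\begin{enumerate}
\item $X$ is the universal cover of a closed nonpositively curved $3$-manifold of rank one;
\item $\G$ is hyperbolic relative to finitely generated proper subgroups with {\rm(RD$_2$)}, for instance subgroups of polynomial growth of degree at most $4$.
\end{enumerate}
In these cases $\wp(t,x,y)/\wp(t,x,x)$ converges, as conjectured by Davies \cite{Dav}.
\end{cor}

Case (2) includes non-elementary hyperbolic groups, and hence recovers \eqref{llt} in negative curvature.

The exponent $3/2$ was obtained for rank one symmetric spaces by Bougerol \cite{Bo}. For finitely supported random walks it is due to Gerl--Woess \cite{GW} and Lalley \cite{La} on free groups and, in the symmetric case, to Gou\"ezel--Lalley \cite{GL} and Gou\"ezel \cite{Go} on hyperbolic groups. Dussaule \cite{Du} treated spectrally non-degenerate walks on relatively hyperbolic groups. Non-degeneracy is automatic when the peripheral subgroups have growth of degree at most $4$ \cite{DG,DDG}. The proofs in \cite{GL,Go,LL,Du} rest on Ancona inequalities and thermodynamic formalism. They do not cover closed graph manifolds, whose groups are not hyperbolic relative to any proper subgroups \cite{BDM}.

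Some restriction on the group is to be expected. The group $\Z^5*\Z^5$ has contracting elements and rapid decay of degree $5/2$, and it carries symmetric finitely supported walks with exponent $5/2$ \cite{Ca}. See \cite{DPT} for other exponents. Rapid decay was used to bound return probabilities from below in \cite{CPS}. Here it is combined with weighted estimates in the manner of Agmon \cite{Ag} to produce a spectral gap.

Theorem~\ref{main} is the combination of two results, the first of which concerns all acylindrically hyperbolic groups. Let $Z$ be the Cayley graph of $\G$ for a symmetric, possibly infinite, generating set, and let $n$ be its metric. Call $Z$ \emph{admissible} if it is unbounded, it is quasi-isometric to a tree, and the action is acylindrical. The last condition means that for each $r$ there are $L,C$ such that, if $n(g,h)\ge L$, at most $C$ elements move both $g$ and $h$ by at most $r$. Every acylindrically hyperbolic group has an admissible graph \cite{Ba}.

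Let $D$ be a Dirichlet fundamental domain centred at $o\in X$, with its boundary adjusted so that its translates partition $X$. For $\l\le\l_0$ put
\[ G_\l(x,y)=\int_0^\infty e^{\l t}\wp(t,x,y)\,dt,\qquad \sG_\l(g,h)=\int_{gD}\int_{hD}G_\l . \]
We identify a $\G$-invariant kernel $\sa$ on $\G\times\G$ with the function $\sa(g)=\sa(e,g)$. Its operator norm on $\ell^2(\G)$ is $\|\sa\|$, and $\sa^{[r]}=\sa1_{\{n\le r\}}$. Let $\A$ be the class of invariant kernels $\sa\ge0$ such that $\inf_F\|\sa1_{\G\setminus F}\|=0$, where $F$ runs over finite sets. We say that $\Delta$ is \emph{non-degenerate along $Z$} if
\begin{equation}\tag{ND}
\sG_{\l_0}^{[r]}\in\A\quad\text{for every }r.
\end{equation}
The balls of $Z$ are usually infinite. This condition is modelled on the one in \cite{DG}.

\begin{theo}\label{crit}
Assume that $\Delta$ is non-degenerate along an admissible graph. Then there is $\e>0$ such that, for all $x\ne y$, $G_\l(x,y)$ is a holomorphic function of $\sqrt{\l_0-\l}$ in the disc of radius $\e$. The spectrum of $\Delta$ in $[\l_0,\l_0+\e^2)$ is purely absolutely continuous, and \eqref{exp} holds with $C_0>0$.
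\end{theo}

\begin{theo}\label{nd}
Under the assumptions of Theorem~\ref{main}, $\Delta$ is non-degenerate along some admissible graph.
\end{theo}

We do not treat connected sums with a Sol summand, and we do not determine the exact asymptotics for Seifert manifolds.

Section~\ref{s2} contains the estimates valid for any admissible graph. Theorem~\ref{nd} is proved in Section~\ref{s3}. In Section~\ref{s4} we find an infinite-dimensional substitute for the algebraic system of \cite{La}, and deduce that $G_\l$ has a Puiseux expansion at $\l_0$. In Section~\ref{s5} we show that the singularity is a square root. The remaining proofs are completed in Section~\ref{s6}. The Appendix verifies (RD$_2$) for the groups we need.

\begin{remark}
The constants $c,C>0$ may change from line to line, and never depend on $\l\in[0,\l_0]$. The symbol $\asymp$ denotes two-sided bounds with such constants. We write $s=\l_0-\l$, and often omit the subscript $\l$.
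\end{remark}

\section{Potential theory and quasi-trees}\label{s2}

\subsection{Admissible graphs}
Let $Z$ be admissible. Adding finitely many generators changes $n$ by a bounded factor and does not affect (ND). We therefore assume that
\[ d(gD,hD)\le10\ \Longrightarrow\ n(g,h)\le1 . \]
Write $|g|=n(e,g)$ and $(g|h)=\frac12(|g|+|h|-n(g,h))$. Let $B(z,r)$ be the closed ball of $Z$, and put $B_r=B(e,r)$ and $Y_r=B_rD\subset X$.

The graph $Z$ is hyperbolic and has the \emph{bottleneck property} (see \cite{Ba}): there is an integer $b$ such that every path from $g$ to $h$ meets $B(z,b)$, for every vertex $z$ of a geodesic $[g,h]$.

A \emph{branch of level $j$} is a component $\CC$ of the subgraph spanned by $\{|g|\ge j\}$. If $g,h\in\CC$, then $[g,h]$ stays in $\{|\cdot|\ge j-b\}$, so $(g|h)\ge j-C$. Therefore
\begin{equation}\label{diam}
\operatorname{diam}(\CC\cap B_{j+r})\le 2r+C .
\end{equation}

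\begin{lem}\label{glue}
There are a finite set $F\subset\G$ and a constant $C$ with the following properties.
\begin{enumerate}
\item For each $g$ there is $f\in F$ with $|gf|\ge|g|+3$.
\item To each $(a_1,a_2,a_3)\in\G^3$ one can assign $f_1,f_2,f_3\in F$ so that the map $(a_i)\mapsto(f_ia_i)\in\G\backslash\G^3$ is at most $C$-to-one.
\item Fix $k$. To each $(a_1,a_2)$ with $|a_1|=|a_2|=k$ one can assign $f_1,f_2\in F$ so that the map $(a_i)\mapsto(f_1a_1)^{-1}f_2a_2$ is at most $C$-to-one and takes values of length within $C$ of $2k$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Theorem 1.1]{Os}, $\G$ has four independent loxodromic elements. Let $F$ consist of their $T$-th powers, with $T$ large. In this proof $O(1)$ is independent of $T$. For distinct $f,f'\in F$, both $(f|f')$ and $(f^{-1}|f'^{-1})$ are $O(1)$. By hyperbolicity, given $a$, each of the conditions $(a^{-1}|f)=O(1)$ and $(f^{-1}|a)=O(1)$ fails for at most one $f\in F$. The first condition gives (1).

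By the second, we can choose distinct $f_i$ with $|f_ia_i|=|f_i|+|a_i|+O(1)$. For large $T$ this gives $(f_ia_i|f_ja_j)=O(1)$ when $i\ne j$. Thus $[f_ia_i,f_ja_j]$ passes within $O(1)$ of $e$ and of $f_i$, and the length estimate in (3) follows.

Suppose that two tuples have the same $f_i$ and that $\gamma f_ia_i=f_ia_i'$ for all $i$. In case (2), $e$ and $\gamma$ are both within $O(1)$ of the three sides of one triangle, so $|\gamma|=O(1)$. Hence $|a_1|=|a_1'|+O(1)$ in both cases. Comparing positions along $[f_1a_1',f_2a_2']$, we see that $\gamma$ moves $e$ and $f_1$ by $O(1)$. For large $T$, acylindricity bounds the number of such $\gamma$.
\end{proof}

\subsection{The Green function}
As in \cite[Lemma 2.1]{LL}, $G_{\l_0}$ is finite off the diagonal. Indeed, otherwise the positive $\l_0$-harmonic function $\phi$ is unique up to a factor \cite{Su}. A weak limit of $G_\l/\sG_\l(e)$ is then a nonzero invariant kernel of the form $c\phi(x)\phi(y)$. So $\phi$ descends to $M$, which contradicts $\l_0>0$.

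Put $w_h=G_\l1_{hD}$. Near $hD$ this function is bounded above and below, and elsewhere it satisfies Harnack's inequality. Hence, for $x\in gD$, $y\in hD$ and fixed $f\in\G$,
\begin{equation}\label{har}
w_h(x)\asymp\sG(g,h)\asymp\sG(gf,h),\qquad G(x,y)\asymp\sG(g,h)\ \text{ if }n(g,h)\ge2 .
\end{equation}
By the Schur test, $1_{gD}G1_{hD}$ has norm at most $C\sG(g,h)$ on $L^2(X)$.

Let $Q(v)=\int(|\nabla v|^2-\l v^2)$, so that $Q(v)\ge s\int v^2$. If $\l<\l_0$, $\phi\in L^2$, $w=G_\l\phi$, and $\psi$ is bounded and Lipschitz, integration by parts gives
\begin{equation}\label{agmon}
Q(\psi w)=\int|\nabla\psi|^2w^2+\int\psi^2w\phi .
\end{equation}
The next lemma adapts \cite[Lemma 2.5]{Go} to the spheres of $Z$.

\begin{lem}\label{sphere}
We have $\sG(g,k)\sG(k,h)\le C\sG(g,h)$, and $\sum_{|g|=j}\sG(g)^2\le C$ for all $j$.
\end{lem}
\begin{proof}
By monotone convergence we may take $\l<\l_0$. For small $c$, the function $v=(c\,\sG(k,h)w_k-w_h)_+$ vanishes on $kD$ by \eqref{har}. Thus $Q(v)=-\int_{hD}v\le0$, so $v=0$. This proves the first inequality.

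Let $\Sigma_j$ be the sum in the statement, and let $\Sigma=\sup_j\Sigma_j$, which is finite. The first inequality gives
\begin{equation}\label{legs}
\sG(fa,f'a')\ge c\,\sG(a)\sG(a')\qquad(f,f'\in F).
\end{equation}
By Lemma~\ref{glue}(3), $\Sigma_j^2\le C\Sigma$ for all $j$. Hence $\Sigma\le C$.
\end{proof}

The class $\A$ is closed under sums, under products, and under passage to smaller nonnegative kernels. Invariant kernels dominated by an element of $\A$ which tend to zero pointwise also tend to zero in norm. Moreover $\sG_0\in\A$: the contribution of times $t\le T$ is in $\ell^1$, and the rest has norm $O(e^{-\l_0T})$.

\subsection{Cutting at a bottleneck}
Choose a smooth equivariant partition of unity $(\varphi_g)$, with $\varphi_g$ supported within distance $1$ of $gD$. For $\CC\subset\G$ set $\chi_\CC=\sum_{g\in\CC}\varphi_g$. Let $\sJ$ be the indicator of $\{d(gD,hD)\le2\}$, and put $\kappa=b+1$.

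Let $\eta(\mu)=\int\eta_0(t)\cos(t\sqrt\mu)\,dt$, where $\eta_0\ge0$ is smooth and supported in $(-1,1)$, so close to $0$ that $\eta>0$ on $[0,\l_0]$. By finite propagation speed, $S=\eta(\Delta)$ has a smooth invariant kernel supported in $\{d\le1\}$. Also $Sv(x)=\eta(\l)v(x)$ if $v$ is $\l$-harmonic in the ball of radius $2$ about $x$.

\begin{lem}\label{markov}
Let $\CC$ be a component of $Z\setminus B(z,b)$, let $0\le\l<\l_0$, and put $\K=\eta(\l)^{-2}S[\Delta,\chi_\CC]S$. The kernel of $\K$ is bounded by $C$, and is supported on pairs of points of $B(z,\kappa)D$ at distance at most $2$. If $g\in\CC$ and $h\notin\CC$ are outside $B(z,\kappa)$, then $G=G\K G$ on $gD\times hD$.
\end{lem}
\begin{proof}
The support of $d\chi_\CC$ is within distance $1$ of $B(z,b)D$, which gives the assertions on $\K$. Let $x\in gD$ and $y\in hD$. Then $\chi_\CC=1$ near $x$ and $\chi_\CC=0$ near $y$. So $\chi_\CC G(\cdot,y)$ is in $L^2$, and its image under $\Delta-\l$ is $[\Delta,\chi_\CC]G(\cdot,y)\in L^2$. Hence $G(x,y)=(G[\Delta,\chi_\CC]G)(x,y)$. Each insertion of $S$ multiplies this by $\eta(\l)$.
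\end{proof}

In particular, for every vertex $z\in[g,h]$,
\begin{equation}\label{cut}
\sG(g,h)\le C\sum_{k\in B(z,\kappa)}\sG(g,k)\sG(k,h).
\end{equation}
If $g$ or $h$ belongs to $B(z,\kappa)$, this is trivial.

\section{Non-degeneracy}\label{s3}

In this section we make the assumptions of Theorem~\ref{main}.

\begin{lem}\label{gate}
There are an admissible graph $Z$ and constants $L,C$ such that, whenever two geodesics $[x,y]$ and $[a,a']$ of $Z$ are at distance at least $L$,
\[ |\varrho(x,a)-\varrho(x,a')-\varrho(y,a)+\varrho(y,a')|\le C . \]
\end{lem}
\begin{proof}
Let $E$ be the maximal virtually cyclic subgroup containing the contracting element $\gamma_0$. The sets $W_g=gEp_0$, $g\in\G/E$, with their nearest point projections, satisfy the projection axioms of \cite{BBF}; see also \cite{ACT}.

We use the following results of \cite[Sections 3 and 4]{BBFS}. After a bounded equivariant change of the projection distances $d_W$, there is $\theta$ such that the following holds for all large $K$. Join $W'$ and $W''$ by an edge if $d_W(W',W'')\le K$ for all other $W$. The resulting graph $\mathcal P$ is a quasi-tree. The vertices $W$ with $d_W(W',W'')>K$ are the interior vertices of a path from $W'$ to $W''$. The endpoints of a path which stays at distance at least $3$ from $W$ have $d_W\le\theta$.

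Two distinct vertices have a common stabilizer of bounded order, so the action on $\mathcal P$ is acylindrical \cite[Theorem 3.9]{BBFS}. The graph is unbounded by \cite[Theorem 3.10]{BBFS}, applied to $\gamma_0^{iT}f\gamma_0^{iT}$, $i=0,1,2$, with $f\notin E$ and $T$ large. As the action on vertices is transitive, $g\mapsto W_g$ is a quasi-isometry from some Cayley graph $Z$ to $\mathcal P$.

If $L$ is large, the above path from $W_x$ to $W_a$ has a vertex $W$ far from the images of both $[x,y]$ and $[a,a']$. Then
\[ d_W(W_x,W_a)>K,\qquad d_W(W_x,W_y)\le\theta,\qquad d_W(W_a,W_{a'})\le\theta . \]
A geodesic of $\mathcal S$ whose endpoints have sufficiently distant projections to a contracting set passes close to both projections \cite{ACT}. So, if $K$ was chosen large, the four geodesics from $xp_0,yp_0$ to $ap_0,a'p_0$ pass within bounded distance of one point. The inequality follows.
\end{proof}

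\begin{proof}[Proof of Theorem~\ref{nd}]
Take $Z$ from Lemma~\ref{gate}. Fix $\l\in[0,\l_0)$ and put $w=w_e$. Let $\Theta_k=\|1_{Y_k}G_\l1_{Y_k}\|$. This is the least constant such that $\int_{Y_k}v^2\le\Theta_kQ(v)$ on $H^1(X)$, and
\begin{equation}\label{theta}
c\le\Theta_k\le\min\{s^{-1},\,C\|\sG^{[2k]}\|\}.
\end{equation}

\emph{Step 1. Weights.} For $j\ge0$ set $h_j(g)=\varrho(g,B_j)-\varrho(g,B_{j+1})\ge0$. This function is $2$-Lipschitz for $\varrho$ and vanishes on $B_j$. Moreover
\begin{equation}\label{tele}
\varrho(e,g)=\sum_{j<k}h_j(g)\qquad(g\in B_k).
\end{equation}
Put $L'=L+2b+1$, and let $a,a'$ belong to one branch of level $j+L'$. Geodesics between points of $B_{j+1}$ stay in $B_{j+1+b}$. So Lemma~\ref{gate} shows that $\varrho(x,a)-\varrho(x,a')$ is independent of $x\in B_{j+1}$, up to a bounded error. Hence $|h_j(a)-h_j(a')|\le C$.

Replace $h_j$ by its infimum on each such branch, call the result $\tilde h_j$, and set $H_j=\sum_g\tilde h_j(g)\varphi_g$. Then, uniformly in $j$,
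\[ |H_j-h_j(g)|\le C\text{ on }gD,\qquad H_j=0\text{ on }Y_{j-1},\qquad |\nabla H_j|\le C1_{Y_{j+L'}} . \]

\emph{Step 2. Weighted $\ell^2$ bounds.} By \eqref{diam}, there is an integer $r_0\ge1$ which bounds the diameter of $\CC\cap B_{j+L'}$ for all $j$ and all branches $\CC$ of level $j$. Put $\Theta=\Theta_{r_0}$, and $\xi_k=\Theta_k/\Theta\ge1$ for $k\ge r_0$. The sets $\CC D$ for distinct branches of level $j$ are at distance at least $10$ from one another. Summing over them gives
\[ \int_{Y_{j+L'}}v^2\le\Theta\,Q(v)\qquad\text{if }v\in H^1(X)\text{ vanishes on }Y_{j-1}. \]
Apply \eqref{agmon} to $\psi=\exp(\tau\min\{H_j,T\})-1$, with $0<\tau\le1$. We have $\psi\le C\tau$ on $D$, and $|\nabla\psi|^2\le C\tau^2(1+\psi^2)1_{Y_{j+L'}}$. By Lemma~\ref{sphere},
\[ Q(\psi w)\le C\tau^2\big(\Theta\,Q(\psi w)+j+1\big). \]
Choose $\tau=c\,\Theta^{-1/2}$ with $c$ small. Then $Q(\psi w)\le C(j+1)/\Theta$. Using the definition of $\Theta_k$ and letting $T\to\infty$, we get
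\[ \sum_{g\in B_k}e^{2\tau h_j(g)}\sG(g)^2\le Ck\,\xi_k\qquad(j<k,\ k\ge r_0). \]
If $g\in B_k$ and $\varrho(e,g)\ge ik/\tau$, then $h_j(g)\ge i/\tau$ for some $j<k$, by \eqref{tele}. Hence
\[ \|\sG^{[k]}1_{\{\varrho\ge ik/\tau\}}\|_2\le Ck\sqrt{\xi_k}\,e^{-i}. \]

\emph{Step 3. Rapid decay.} Apply (RD$_2$) on each shell $ik/\tau\le\varrho<(i+1)k/\tau$, and sum over $i$. Since $\tau^{-2}\asymp\Theta$, we obtain, for every integer $T\ge0$,
\begin{equation}\label{tail}
\|\sG^{[k]}1_{\{\varrho\ge Tk/\tau\}}\|\le C\,\Theta\,k^3\sqrt{\xi_k}\,e^{-T/2}.
\end{equation}
With $T=0$, this and \eqref{theta} give $\xi_k\le Ck^3\sqrt{\xi_{2k}}$. The number $\xi=\sup_k\xi_k/k^6$ is finite by \eqref{theta}, and satisfies $\xi\le C\sqrt\xi$. Thus $\xi_k\le Ck^6$.

Now take $k=2r_0$, and split $\sG^{[k]}$ at the radii $R\ge1$ and $Tk/\tau$. We get
\[ \Theta\le C\|\sG^{[k]}\|\le CR^2+CT^2\Theta\,\|\sG_{\l_0}^{[k]}1_{\{\varrho>R\}}\|_2+C\Theta e^{-T/2}. \]
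Since $\sG_{\l_0}^{[k]}\in\ell^2$, we can choose $T$ and then $R$, independently of $\l$, so that the last two terms add up to at most $\Theta/2$. Therefore $\Theta\le C$ and $\tau\ge c$. Letting $\l\to\l_0$ in \eqref{tail} gives (ND), because $\varrho$-balls are finite.
\end{proof}

\section{A functional equation for the Green function}\label{s4}

In this section and the next, $Z$ is any admissible graph for which (ND) holds.

\subsection{The equation}
Put $\ell=10\kappa$ and $I=\{g:\ell/2\le|g|\le3\ell\}$. We identify $\G$-invariant kernels on $X\times X$ with functions on $X\times D$, and write $|u|(g,h)=\sup_{gD\times hD}|u|$. Let $\B$ be the Banach space of complex invariant Borel kernels $u$ such that $|u|$ is supported in $I$ and $\|u\|:=\|\,|u|\,\|$ is finite.

Let $u_\l\in\B$ be the restriction of $G_\l$. The map $\l\mapsto u_\l$ is continuous on $[0,\l_0]$, by \eqref{har} and (ND). It is holomorphic for $\operatorname{Re}\l<\l_0$. Here and below we use that pointwise holomorphy, together with a common majorant of finite norm, implies holomorphy in norm, by Cauchy's estimates.

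For each $g$ with $|g|\ge\ell$, fix a geodesic $[e,g]$ and put $m=\lfloor|g|/\ell\rfloor$. For $1\le i<m$, let $z_i$ be its vertex of length $i\ell$. Let $\K_i$ be the operator of Lemma~\ref{markov} for the component of $g$ in $Z\setminus B(z_i,b)$. Define
\[ \Pi_\l(u)(a,y)=(u\K_{m-1}u\cdots\K_1u)(a,y),\qquad a\in gD,\ y\in D . \]
This is bounded by $C^m\big((|u|\sJ)^{m-1}|u|\big)(g,e)$. All $m$ factors $u$ are evaluated on pairs of cells whose relative position is in $I$. So repeated use of Lemma~\ref{markov} gives
\begin{equation}\label{prod}
\Pi_\l(u_\l)=G_\l\qquad(0\le\l<\l_0).
\end{equation}
For the same reason, the partial products to the left and to the right of any $\K_i$ agree with $G_\l$ on the support of $\K_i$.

Identity \eqref{prod} determines the Green function far from the diagonal in terms of $u_\l$. A Dirichlet problem brings us back. Fix $m\ge4$ and put $N=m\ell$. Let $\Omega\subset Y_{N+2}$ be the open $2$-neighbourhood of $Y_{N+1}$, and let $G^\Omega_\l$ be its Dirichlet Green function.

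The blocks of $G_{\l_0}^\Omega$ are dominated by $C\sG_{\l_0}^{[2N+4]}$. Hence $G^\Omega_{\l_0}$ is a bounded operator, and the Dirichlet spectrum of $\Omega$ starts strictly above $\l_0$. For small $\e$ and $\operatorname{Re}\l\le\l_0+\e$,
\[ |G_\l^\Omega|\le G^\Omega_{\l_0+\e}=\sum_{j\ge0}\e^j(G^\Omega_{\l_0})^{j+1}. \]
The blocks of the right side are dominated by an invariant kernel of finite norm. By Harnack's inequality and interior estimates, so are the values and gradients of $G_\l^\Omega$ on pairs of cells of $Y_{N+1}$ with $n\ge2$.

The function $\chi=\chi_{B_N}$ has its gradient supported in the layer $A=Y_{N+1}\setminus Y_{N-1}$. Set $P_\l(x,\cdot)=-[\Delta,\chi]G^\Omega_\l(x,\cdot)$. Applying $G^\Omega_\l$ to $(\Delta-\l)(\chi G_\l(\cdot,y))$ and integrating by parts, we find for $x\in Y_{N-3}$, $y\in D$ and $0\le\l<\l_0$ that
\begin{equation}\label{dir}
G_\l(x,y)=G_\l^\Omega(x,y)+\int_AP_\l(x,a)\,\Pi_\l(u_\l)(a,y)\,da .
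\end{equation}
Replace $u_\l$ by $u$ on the right side, restrict to $I$, and call the result $\Phi(\l,u)$. By the bounds above, $\Phi$ is a holomorphic map from $\mathcal W\times\B$ to $\B$, where $\mathcal W$ is a complex neighbourhood of $[0,\l_0]$. By continuity,
\[ u_\l=\Phi(\l,u_\l)\qquad(0\le\l\le\l_0). \]

\subsection{The linearization}

\begin{prop}\label{fred}
If $m$ is large, $1-\partial_u\Phi(\l,u_\l)$ is Fredholm for all $\l\in[0,\l_0]$, and is invertible for $\l=0$.
\end{prop}
\begin{proof}
By \eqref{prod} and the sentence following it, the derivative is $\sum_{i=1}^mT_i$, where
\[ T_iu(x,y)=\int_AP_\l(x,a)\,(G\K_i\,u\,\K_{i-1}G)(a,y)\,da . \]
Here $G\K_m$ and $\K_0G$ stand for the identity. At $\l_0$ the formula follows by dominated convergence. We have $|P_\l|\le CG^\Omega_\l$, with $C$ independent of $m$. Hence, for $g\in I$,
\begin{equation}\label{Ti}
|T_iu|(g,e)\le C\sum_{k,k'}\mathsf P(g,k)\,|u|(k,k')\,\sG(k',e),\qquad \mathsf P(g,k)=\sup_{gD}G^\Omega_\l(1_Aw_k),
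\end{equation}
where the sum is over $|k|\le i\ell+\kappa$ and $\big||k'|-(i-1)\ell\big|\le\kappa$. In this range,
\begin{equation}\label{P}
\mathsf P\le C\big(\sG^{[2N]}1_{\{n\ge N-3\ell\}}\big)\,\sG^{[3N]}\in\A .
\end{equation}

\emph{Step 1. The case $\l=0$.} The ranges of $k'$ for different $i$ are disjoint. So $\|\sum T_i\|\le C\|\sG_01_{\{n\ge N-3\ell\}}\|\,\|\sG_0\|^2$. This tends to $0$ as $m\to\infty$, since $\sG_0\in\A$.

\emph{Step 2. Terms with large $i$ are compact.} Choose $i_0\ge1$ such that, when $|k'|\ge i_0\ell-\kappa$, only finitely many elements move both $e$ and $k'$ by at most $6\ell$. This choice does not depend on $m$.

Let $i>i_0$ and $\e>0$. By (ND) and \eqref{P}, there is a finite set $F'$ such that the terms of \eqref{Ti} with $g^{-1}k\notin F'$ or $k'\notin F'$ contribute a kernel of norm at most $\e\|u\|$.

Now fix $\alpha=g^{-1}k$ and $k'$ in $F'$. The corresponding term vanishes unless $|g|\le3\ell$ and $n(g\alpha,k')\le3\ell$. If $g_1$ and $g_2$ both satisfy these conditions, $g_2g_1^{-1}$ moves $e$ and $k'$ by at most $6\ell$. So only finitely many $g$ occur.

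Thus, outside a fixed finite set of pairs of cells, $T_iu$ has norm at most $\e\|u\|$. Near each of these pairs, the formula for $T_iu$ defines a function which is $\l$-harmonic in both variables and bounded by a constant times $\|u\|$. By the Arzel\`a--Ascoli theorem, $T_i$ is compact.

\emph{Step 3. The other terms are small.} By monotonicity, it suffices to bound the right side of \eqref{Ti} at $\l=\l_0$. Let $\mathcal O$ be the Riemannian ball of radius $\rho$ about $ko$, and put
\[ w'=(G-G^{\mathcal O})1_{kD},\qquad \mathsf E_\rho(g,k)=\sup_{gD}w' . \]
The kernel $\mathsf E_\rho$ is invariant and at most $C\sG$. It tends to $0$ pointwise as $\rho\to\infty$, by Dini's theorem.

Let $R_t=e^{-t(\Delta-\l_0)}$, and let $R^\Omega_t$ be its Dirichlet version. The function $w'$ is the expected time, weighted by $e^{\l_0t}$, which Brownian motion spends in $kD$ after first leaving $\mathcal O$. So $R_tw'\le w'$, and $w'=w_k$ outside $\mathcal O$.

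Suppose that $|k|\le i_0\ell+\kappa$, and take $m$ so large that $\mathcal O\subset Y_{N-1}$ for all such $k$. By Lemma~\ref{glue}(1), every point of $A$ is within bounded distance of a cell outside $Y_{N+2}$. Using \eqref{har}, we get on $\Omega$
\[ w'-R_1^\Omega w'\ge R_1(1_{X\setminus\Omega}w')\ge c\,1_Aw_k . \]
Apply $R_t^\Omega$ and integrate in $t$. The left side telescopes, so
\[ c\,G^\Omega(1_Aw_k)\le\int_0^1R_t^\Omega w'\,dt\le w' . \]
Hence $\mathsf P\le C\mathsf E_\rho$, with $C$ independent of $m$ and $\rho$. With $r=(i_0+4)\ell$, we obtain
\[ \Big\|\sum_{i\le i_0}T_i\Big\|\le C\|\mathsf E_\rho^{[r]}\|\,\|\sG_{\l_0}^{[r]}\| . \]
By (ND) this is less than $1/2$ for large $\rho$. So $1-\sum T_i$ is the sum of an invertible operator and a compact one.
\end{proof}

\begin{prop}\label{puiseux}
There are an integer $\nu\ge1$ and a holomorphic map $U$ from a disc about $0$ to $\B$ such that $u_{\l_0-\s^\nu}=U(\s)$ for small $\s\ge0$. For each $r$, the operator $\sG^{[r]}_{\l_0-\s^\nu}$ also extends holomorphically to a neighbourhood of $\s=0$.
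\end{prop}
\begin{proof}
Fix $m$ as in Proposition~\ref{fred}. By the Lyapunov--Schmidt reduction, near $(\l_0,u_{\l_0})$ the set $\mathcal V=\{u=\Phi(\l,u)\}$ is an analytic subset of a finite-dimensional complex submanifold of $\mathbb C\times\B$.

By the analytic Fredholm theorem, $1-\partial_u\Phi(\l,u_\l)$ is invertible outside a discrete subset of $[0,\l_0)$. Where it is invertible, $\mathcal V$ is locally the graph of $\l\mapsto u_\l$. So one of the finitely many irreducible components of $\mathcal V$ at $(\l_0,u_{\l_0})$ has dimension one and contains an open piece of the real arc $\l\mapsto(\l,u_\l)$. By analyticity it contains the whole end of this arc. The Puiseux parametrization of this component, after a rotation of the parameter, is $\s\mapsto(\l_0-\s^\nu,U(\s))$.

The last assertion follows by integrating \eqref{dir} over cells, for a possibly larger $N\ge r+3$.
\end{proof}

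With $m$ fixed, substitute $\l=\l_0-\s^\nu$ and $U(\s)$ into the right side of \eqref{dir} when $x\in Y_{\ell-1}$, and into $\Pi_\l$ when $x\notin Y_{\ell-1}$. This defines an invariant kernel $G^\s$ on all of $X$, for $\s$ in one fixed disc. On $X\times D$, the difference $G^\s-G_\l^\Omega$ is locally bounded and holomorphic in $\s$. For $\s>0$ we have $G^\s=G_\l$.

By analytic continuation, for every $\s$ in the disc, $G^\s$ restricts to $U(\s)$ on $I$ and satisfies $(\Delta_x-\l)G^\s=\delta_y$. The identities for partial products after \eqref{prod} also hold for $G^\s$.

\section{The singularity at $\l_0$}\label{s5}

\subsection{The leading exponent}
As in \cite{GL,Go,LL}, the exponent comes from comparing the second derivative of the Green function with the cube of the first. Thanks to Proposition~\ref{puiseux}, a comparison up to constants is enough.

Put $t_j=\sG_\l^j(e,e)$, where $\sG^j$ is the matrix power. By the resolvent identity and \eqref{har}, $\partial_\l^{j-1}\sG\asymp\sG^j$ entry by entry, and each fixed entry of $\sG^j$ is comparable to $t_j$. The operator $\partial_\l^{j-1}\sG^{[r]}$ is a nonzero meromorphic function of $\s$. Its leading coefficient has a nonzero entry, so its norm is comparable to one of its entries. Thus, for fixed $j$ and $r$, as $\l\to\l_0$,
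\begin{equation}\label{norms}
\|(\sG^j)^{[r]}\|\asymp t_j\asymp\partial_\l^{j-1}\sG_\l(e).
\end{equation}

\begin{prop}\label{half}
As $\l\to\l_0$, $t_2\asymp s^{-1/2}$.
\end{prop}
\begin{proof}
Let $j\ge2$. Then $t_{j+1}$ is the sum of $\prod_{i=0}^j\sG(a_i,a_{i+1})$ over $\G$-orbits of closed polygons $a_0,\dots,a_j,a_{j+1}=a_0$. Some vertex of $[a_0,a_2]$ is within bounded distance of both $[a_0,a_1]$ and $[a_1,a_2]$. By the bottleneck property it is also within $b$ of a side $[a_i,a_{i+1}]$ with $2\le i\le j$.

Apply \eqref{cut} to these three sides. The three new points are at mutual distance at most a fixed $r$. Summing first over the $a_i$ and using \eqref{norms}, we get
\begin{equation}\label{tree}
t_{j+1}\le C\sum_{i=2}^j\Big((\sG^2)^{[r]}(\sG^i)^{[r]}(\sG^{j+2-i})^{[r]}\Big)(e,e)\le C(j)\sum_{i=2}^jt_2\,t_i\,t_{j+2-i}.
\end{equation}

If $t_2$ were bounded, every $t_j$ would be bounded, by induction. The Puiseux series of $\sG_\l(e)$ would then contain only integer powers of $s$. This is impossible: $\sG_\l(e)$ is the Laplace transform of the positive function $\langle e^{-t\Delta}1_D,1_D\rangle$, and so is singular at its abscissa of convergence $\l_0$.

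Hence $\sG_{\l_0}(e)-\sG_\l(e)\sim cs^\alpha$ with $0<\alpha<1$. Consequently $t_2\asymp s^{\alpha-1}$ and $t_3\asymp s^{\alpha-2}$. By \eqref{tree}, $t_3\le Ct_2^3$. By Lemma~\ref{glue}(2) and \eqref{legs},
\[ t_3\ge c\sum_{a_1,a_2,a_3}\sG(a_1)^2\sG(a_2)^2\sG(a_3)^2=c\,t_2^3 . \]
So $\alpha-2=3(\alpha-1)$, that is, $\alpha=1/2$.
\end{proof}

In particular $\nu$ is even. On $I$ we have $|\partial_\l u_\l|\le C\sG^2$, by \eqref{har}. Therefore, for some $U_1\in\B$,
\begin{equation}\label{lead}
U(\s)=U(0)+\s^{\nu/2}U_1+O(\s^{\nu/2+1}).
\end{equation}

\subsection{No other fractional powers}

\begin{prop}\label{sqrt}
$U$ is a holomorphic function of $\s^{\nu/2}=\sqrt{\l_0-\l}$.
\end{prop}
\begin{proof}
For $\phi\in\ell^2(\G)$ and $i\ge1$, set
\[ V_i\phi(g)=1_{\{|g|\ge(i+1)\ell\}}\sum_{k\in B(z_i,\kappa)}\sG(g,k)\phi(k),\qquad V=\sum_iV_i, \]
where $z_i$ is the vertex chosen on $[e,g]$ in Section~\ref{s4}. We claim that
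\begin{equation}\label{V}
\|V\|\le Cs^{-1/2}.
\end{equation}
We may take $\phi\ge0$. In the sum, $g$ and $k$ belong to one branch $\CC$ of level $i\ell-\kappa$. Moreover $k$ lies in $\CC'=\CC\cap B_{i\ell+\kappa}$, which has bounded diameter by \eqref{diam}. Let $w=\sum_{k\in\CC'}\phi(k)w_k$. By \eqref{norms} and Proposition~\ref{half}, $\int w^2\le Cs^{-1/2}\sum_{\CC'}\phi^2$.

Apply \eqref{agmon} to truncations of $\psi=d(\cdot,\CC'D)$. This gives $s\int\psi^2w^2\le\int w^2$. Since $|g|-i\ell\le C(1+\psi)$ on $gD$, summing over $\CC$ and $i$ yields
\[ \sum_i\sum_g\big(1+s(|g|-i\ell)^2\big)V_i\phi(g)^2\le Cs^{-1/2}\|\phi\|_2^2 . \]
Also $\sum_i(1+s(|g|-i\ell)^2)^{-1}\le Cs^{-1/2}$. So \eqref{V} follows from the Cauchy--Schwarz inequality.

Now let $\omega^{\nu/2}=1$, let $\s>0$ be small, and put $G'=G^{\omega\s}$ and $u=U(\omega\s)-U(\s)$. By \eqref{lead}, $\|u\|=o(\sqrt s)$. Telescoping the product $\Pi_\l$ gives, on $gD\times D$ with $|g|\ge\ell$,
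\[ G'-G=\sum_iG\K_i\,u\,\K_{i-1}G' , \]
with the same convention as before for the two extreme terms.

Let $v(g)=|G'|(g,e)$ for $|g|\ge2$, and $v=1_{\{e\}}$ on $B_1$. The bounds of Section~\ref{s4} show that $v_j=v1_{B_j}$ is in $\ell^2$ for every $j$. For $\ell\le|g|\le j$, the last identity gives
\[ v(g)\le C\sG(g)+C\big((1+V)|u|\sJ v_j\big)(g). \]
By \eqref{V}, the operator $C(1+V)|u|\sJ$ has norm less than $1/2$ when $\s$ is small. Hence $\|v_j\|_2$ is bounded in $j$.

On $Y_1$, the difference $G'(\cdot,y)-G(\cdot,y)$ is square integrable by \eqref{dir}. It is therefore a $\l$-harmonic function in $L^2(X)$, and it vanishes because $\l<\l_0$. Solutions of $u=\Phi(\l,u)$ are continuous in $x$ on each cell, so $U(\omega\s)=U(\s)$. As this holds for every such $\omega$, the proposition follows.
\end{proof}

\section{Proofs of the main theorems}\label{s6}

\subsection{Proof of Theorem~\ref{crit} and Theorem~\ref{main}}
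By Proposition~\ref{sqrt}, the kernel $G^\s$ is holomorphic in $\sqrt s$ on a fixed disc. The same is true of $\langle G_\l\phi,\phi\rangle$ for every $\phi\in C_c^\infty(X)$. Stieltjes inversion gives absolute continuity of the spectrum near $\l_0$.

For \eqref{exp}, we may assume that $y\in D$. Let $\wp^\Omega$ be the Dirichlet heat kernel of $\Omega$. For all $x$, including $x=y$,
\[ \mathcal F(\l):=\int_1^\infty e^{\l t}\wp\,dt=(G_\l-G_\l^\Omega)-\int_0^1e^{\l t}(\wp-\wp^\Omega)\,dt+\int_1^\infty e^{\l t}\wp^\Omega\,dt . \]
The last two terms are holomorphic near $\l_0$. Thus $\mathcal F=\sum_{j\ge0}c_js^{j/2}$, a convergent series with real coefficients. The semigroup property gives $\wp(t+1,x,y)\ge c(x,y)\langle e^{-t\Delta}1_D,1_D\rangle$ with $c(x,y)>0$. By Proposition~\ref{half}, it follows that $c_1<0$.

Let $\mathfrak m$ be the finite signed spectral measure of the pair $\wp(\frac12,x,\cdot)$, $\wp(\frac12,y,\cdot)$. Then, for $t\ge1$,
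\[ \wp(t,x,y)=\int e^{-(t-1)\mu}\,d\mathfrak m(\mu),\qquad \mathcal F(\l)=e^\l\int\frac{d\mathfrak m(\mu)}{\mu-\l}. \]
By Stieltjes inversion, on an interval with left endpoint $\l_0$,
\[ e^\mu\,d\mathfrak m(\mu)=\frac1\pi\sum_{j\ge0}(-1)^{j+1}c_{2j+1}(\mu-\l_0)^{j+1/2}\,d\mu . \]
The rest of the spectrum contributes an exponentially smaller term. Watson's lemma gives \eqref{exp}, with $C_0=-c_1/(2\sqrt\pi)>0$. This proves Theorem~\ref{crit}. Together with Theorem~\ref{nd}, it proves Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{three} and Corollary~\ref{cor}}
A non-amenable group which is hyperbolic relative to proper subgroups has a contracting element in its Cayley graph \cite{Ya}. So Corollary~\ref{cor}(2) follows from Theorem~\ref{main} and Proposition~\ref{rdrel}.

Let $M$ be as in Theorem~\ref{three}. By geometrization (see \cite{AFW}), each prime summand is of one of the following kinds.
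\begin{itemize}
\item Its group has polynomial growth of degree at most $4$.
\item It is hyperbolic.
\item It is a Seifert manifold over a hyperbolic orbifold, or a non-geometric graph manifold. It then has a finite cover as in Proposition~\ref{rdgraph} (see \cite{KL}).
\item It is non-geometric and has a hyperbolic piece. Its group is then hyperbolic relative to the groups of its maximal graph submanifolds and of its remaining JSJ tori \cite{Dah,BW}. These groups are virtually $\Z^2$, or virtually as in Proposition~\ref{rdgraph}.
\end{itemize}
A free product is hyperbolic relative to its factors. So the Appendix shows that $\pi_1(M)$ has (RD$_2$).

Suppose that $M$ is not Seifert fibred. Unless $M$ is a graph manifold, $\pi_1(M)$ is hyperbolic relative to proper subgroups, and Corollary~\ref{cor}(2) applies. The group of a non-geometric graph manifold is hierarchically hyperbolic \cite{HRSS}, and so acts properly and coboundedly on an injective metric space \cite{HHP}. It is acylindrically hyperbolic \cite{MO}, so it has a Morse element \cite{Si}. Morse subsets of injective spaces are contracting \cite{SZ}. Hence Theorem~\ref{main} applies.

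A closed nonpositively curved $3$-manifold of rank one is irreducible, has non-amenable group, and is neither Seifert nor Sol. This gives Corollary~\ref{cor}(1).

Finally, suppose that $M$ is Seifert fibred. After passing to a finite cover, $\G$ has a central element $\zeta$ of infinite order such that $\G/\langle\zeta\rangle$ is a hyperbolic surface group. The heat kernel $\bar\wp$ of $\bar X=X/\langle\zeta\rangle$ satisfies \eqref{llt}, by Corollary~\ref{cor}(2). The value of $\l_0$ is the same, since $X\to\bar X$ is an amenable covering \cite{BMP}. Put
\[ \wp^\theta(t,x,y)=\sum_je^{2\pi ij\theta}\wp(t,x,\zeta^jy). \]
Then $\wp=\int_0^1\wp^\theta\,d\theta$ and $|\wp^\theta|\le\bar\wp$.

Since $\zeta$ is central, $d(y,\zeta y)$ is bounded. Comparing two consecutive terms, we get $|\wp^\theta(1,\cdot,\cdot)|\le\bar\wp(1,\cdot,\cdot)-c_\theta1_{\{d\le1\}}$ on $\bar X$, with $c_\theta>0$ for $0<\theta<1$. Apply the Schur test with a positive $\l_0$-harmonic function on $\bar X$, and use Harnack's inequality. This shows that the operator with kernel $\wp^\theta(1,\cdot,\cdot)$ has norm less than $e^{-\l_0}$. Thus $t^{3/2}e^{\l_0t}\wp^\theta\to0$ for each such $\theta$, and dominated convergence finishes the proof. \qed

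\section{Appendix: Rapid decay of degree two}

Rapid decay of some degree was proved for relatively hyperbolic groups in \cite{DS1}, and for the $3$-manifold groups above in \cite{CG}. We need control of the degree. The arguments below refine that of \cite{DS1} and the centroid method of \cite{Sa}.

For nonnegative invariant kernels put
\[ \Lambda=\sum_{(x,y,z)\in\G\backslash\G^3}\sa_1(x,y)\,\sa_2(y,z)\,\sa_3(z,x). \]
Property (RD$_2$) says that $\Lambda\le CR^2\prod\|\sa_i\|_2$ when one of the kernels is supported on pairs at distance at most $R$, for $R\ge1$. It passes to overgroups of finite index, by decomposition into cosets. It holds for growth of degree at most $4$, because $\|\phi\|_{\rm op}\le\|\phi\|_1$. We shall use that the trace of a product of three matrices is at most the product of their Hilbert--Schmidt norms.

\begin{prop}\label{rdrel}
A finitely generated group which is hyperbolic relative to finitely generated subgroups $H_1,\dots,H_p$ with {\rm(RD$_2$)} has {\rm(RD$_2$)}.
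\end{prop}
\begin{proof}
Choose geodesics $[x,y]$ equivariantly in a locally finite Cayley graph. By \cite{DS1}, there is $c_0$ such that every geodesic triangle has the following property. The $c_0$-neighbourhood of some peripheral coset $P$ meets all three sides, and the exit point of each side from it is within bounded distance of the entrance point of the next side.

Call $(P,x',y')$ a \emph{passage} of $(x,y)$ if $x',y'\in P$ are within $C_1$ of the entrance and exit points of $[x,y]$. For suitable $C_1$, we can assign equivariantly to each triple $(x,y,z)$ a coset $P$ and points $x',y',z'\in P$ which give passages of all three sides.

Peripheral cosets are undistorted and quasiconvex \cite{DS2}. So each vertex of a geodesic lies between the entrance and exit points of boundedly many cosets.

Let $\sa_1$ be supported on $\{d(x,y)\le R\}$. Sort the triples by the dyadic number $L\ge1$ for which the shortest side of $x'y'z'$ has length in $[L-1,2L-1)$. Then $L\le CR$. Each of the three passages has length at least $L-1$, and has an endpoint within $R+C_1$ of an endpoint of its side. By bounded overlap, any pair has at most $CR/L$ such passages.

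For $x',y'\in H_j$, let $\tilde\sa_i(x',y')^2$ be the sum of $\sa_i(x,y)^2$ over the pairs having $(H_j,x',y')$ as such a passage. This is an $H_j$-invariant kernel, and $\|\tilde\sa_i\|_2^2\le C(R/L)\|\sa_i\|_2^2$. By the trace inequality, the triples with given $(x',y',z')$ contribute at most $\tilde\sa_1(x',y')\tilde\sa_2(y',z')\tilde\sa_3(z',x')$.

Now apply (RD$_2$) in $H_j$ to the shortest side. The class $L$ contributes at most $CL^2(R/L)^{3/2}\prod\|\sa_i\|_2$ to $\Lambda$. The sum over dyadic $L\le CR$ is at most $CR^2\prod\|\sa_i\|_2$.
\end{proof}

\begin{prop}\label{rdgraph}
Let $M'$ be a compact connected oriented $3$-manifold obtained by gluing, along some of their boundary tori, circle bundles over oriented surfaces of negative Euler characteristic. Assume that the two fibre slopes on each glued torus are different. A single closed bundle is allowed. Then $\G=\pi_1(M')$ has {\rm(RD$_2$)}.
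\end{prop}
\begin{proof}
\emph{Step 1. Blocks.} Give each base a hyperbolic metric with geodesic boundary, and take the gluing maps affine. On each bundle choose a connection for which the fibres of the neighbouring pieces are horizontal on the glued tori.

The universal cover is a tree of blocks $X_v$, glued along planes. Each block is a principal $\R$-bundle $\beta:X_v\to\Sigma_v$ over a convex subset of $\mathbb H^2$, with a connection of bounded curvature. For $p,p'\in X_v$, let $t(p,p')$ be the vertical gap after parallel transport along the geodesic from $\beta p$ to $\beta p'$. Hyperbolic triangles have bounded area, so $t$ is additive up to a bounded error. Hence the intrinsic metric of $X_v$ satisfies
\[ 1+d_v(p,p')\asymp1+d(\beta p,\beta p')+|t(p,p')| . \]

\emph{Step 2. Retractions.} For a boundary plane $E$ of $X_v$, let $r_E:X_v\to E$ be parallel transport along the perpendiculars to $\beta E$. This map does not increase horizontal distances, and it changes $t$ by a bounded amount. So it is uniformly coarsely Lipschitz.

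Let $E_0,E_1,E_2$ be consecutive planes along a geodesic of the tree, with $E_0,E_1\subset X_u$ and $E_1,E_2\subset X_v$. Distinct boundary geodesics have uniformly bounded projections to one another. So $r_{E_1}(E_0)$ is within bounded distance of a fibre of $X_u$ in $E_1$. This fibre is horizontal in $X_v$. Therefore $r_{E_2}r_{E_1}(E_0)$ has bounded diameter.

For a point $x$ in a block $X_{v(x)}$, define $q_v(x)\in X_v$ by composing the retractions along the path from $v(x)$ to $v$. By the preceding paragraph, $q_v$ has uniformly bounded image on each half-space which is separated from $X_v$ by two full blocks. On each remaining block it is a composition of at most two retractions. So $q_v$ is uniformly coarsely Lipschitz.

Let $v_0,\dots,v_k$ be the path from $v(x)$ to $v(y)$. Let $\tau_i$ be the first time at which a geodesic from $x$ to $y$ meets $X_{v_{i-1}}\cap X_{v_i}$, with $\tau_i=0$ for $i\le0$ and $\tau_i=d(x,y)$ for $i>k$. Then $d_{v_i}(q_{v_i}x,q_{v_i}y)\le C(1+\tau_{i+3}-\tau_{i-2})$. Since distinct planes are uniformly separated, we get
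\begin{equation}\label{sum}
\sum_{i=0}^k\big(1+d_{v_i}(q_{v_i}x,q_{v_i}y)\big)\le C\big(1+d(x,y)\big).
\end{equation}

\emph{Step 3. Centres.} Identify $\G$ with the orbit of an interior point of a block. Consider a triple $(x,y,z)$ with $d(x,y)\le R$, and let $v$ be the median of $v(x),v(y),v(z)$. Choose equivariantly a point $p\in\Sigma_v$ within bounded distance of the three sides of the triangle $\beta q_vx,\beta q_vy,\beta q_vz$. The \emph{centre} of the triple is the parallel transport of $q_vx$ to the fibre over $p$. By \eqref{sum}, $d_v(q_vx,q_vy)\le CR$, and $p$ is within $CR$ of both $\beta q_vx$ and $\beta q_vy$.

We fix two of the three points, and count the unit balls needed to cover all possible centres.
\begin{itemize}
\item If $x,y$ are fixed, \eqref{sum} shows that $CR$ balls suffice.
\item If $x,z$ are fixed, let $v^*$ be the median farthest from $v(x)$ which occurs, say for $y=y^*$. If $v$ precedes $v^*$ by at least three edges, $q_vz$ is within bounded distance of $q_vy^*$. These vertices together need $CR$ balls, by \eqref{sum} for $(x,y^*)$. For each of the last three vertices, $p$ is near an initial segment of $[\beta q_vx,\beta q_vz]$ of length $CR$. Again $CR$ balls suffice.
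\item If $y,z$ are fixed, the same argument gives $CR$ possibilities for $(v,p)$, up to bounded error. For each of them, the centre is within vertical distance $CR$ of the parallel transport of $q_vy$. So $CR^2$ balls suffice.
\end{itemize}

In the sum $\Lambda$, represent each orbit by the triple whose centre lies in a fixed bounded fundamental domain. Restrict $\sa_1,\sa_2,\sa_3$ to the pairs which occur in these triples. By the three counts, the squared Hilbert--Schmidt norms of the restrictions are at most $CR\|\sa_1\|_2^2$, $CR^2\|\sa_2\|_2^2$ and $CR\|\sa_3\|_2^2$. The trace inequality gives $\Lambda\le CR^2\prod\|\sa_i\|_2$.
\end{proof}

\end{document}
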